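# Entropy factorization for the Sherrington–Kirkpatrick model in an arbitrary external field, up to and beyond β = 1

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every β < 1 and every deterministic external field, we prove that with high probability the SK Gibbs measure satisfies approximate tensorization of entropy with a dimension-free constant. Hence Glauber dynamics has spectral gap Ω(1/n) and mixes in O(n log n) steps from every initial state. For a fixed nonzero uniform field, however weak, the same holds at β = 1 and on an explicit interval beyond it. For β ≤ 0.58 the conclusions hold simultaneously for all fields.

## 1. Results

Call a symmetric matrix *GOE* if its entries on and above the diagonal are independent centered Gaussians, of variance $\beta^2/n$ off the diagonal and $2\beta^2/n$ on it. For such a $J$ let
$$\mu=\mu_{J,h},\qquad \mu_{J,h}(x)=Z^{-1}\exp(\tfrac12x^\top Jx+h\cdot x),\qquad x\in\{\pm1\}^n .$$
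The diagonal of $J$ does not affect $\mu$. Let $\mathrm{Var}_i$ and $\mathrm{Ent}_i$ denote variance and entropy given all spins but the $i$th, and put
$$\mathcal E_\mu(f)=\sum_i\mu[\mathrm{Var}_if],\qquad \mathcal H_\mu(F)=\sum_i\mu[\mathrm{Ent}_iF].$$
We say that $\mu$ satisfies AT$(C)$ if $\mathrm{Ent}_\mu F\le C\,\mathcal H_\mu(F)$ for all $F\ge0$.

**Previous results.**

- *Zero field.* Boban, Li and Oveis Gharan [BLO] proved a spectral gap $\Omega(1/n)$ for $\beta<\frac12+5\cdot10^{-5}$. OpenAI then proved it for all $\beta<1$ [O1], together with cutoff, and showed that it fails at $\beta=1$ [O2]. Other samplers for $\beta<1$ appear in [LSS, DHMR].
- *Arbitrary fields.* Rapid mixing was proved for $\beta<1/4$ [EKZ, AJKPV], then up to $\beta\approx0.295$ [AKV], and then for $\beta<1/2$ by Wang [W] (see also [GSZ]).
- *Large fields.* Rapid mixing holds at any $\beta$ once the field is sufficiently large [BER, PS].

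For a nonzero field that is not large, I know of no earlier mixing result beyond $\beta\approx1/2$. Sampling in a field is posed as an open problem in [DHMR].

**Theorem 1.** Let $\tau\in[0,1)$ and $0<\beta<1+\tau^2/70$. There is $C=C(\beta,\tau)$ such that, for every deterministic $h\in\mathbb R^n$ with $\frac1n\sum_i\tanh^2h_i\ge\tau^2$, the measure $\mu_{J,h}$ satisfies AT$(C)$ with probability $1-o(1)$. The $o(1)$ is uniform in $h$.

With $\tau=0$ this covers every $\beta<1$ and every field. For the uniform field $h_i\equiv H\neq0$ it covers $\beta<1+\tanh^2(H)/70$, which includes the zero-field critical point.

**Theorem 2.** For $\beta\le0.58$ there is $C$ such that, with probability $1-o(1)$, $\mu_{J,h}$ satisfies AT$(C)$ for all $h\in\mathbb R^n$ simultaneously, including fields that depend on $J$.

**Corollary 3.** In both settings, Glauber dynamics has spectral gap and modified log-Sobolev constant at least $1/(Cn)$. Its worst-start $\varepsilon$-mixing time is $O(n\log(n/\varepsilon))$.

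Thus Theorem 1 contains the gap theorems of [BLO] and [O1], and Theorem 2 raises the threshold $1/2$ of [W]. We do not reach the whole de Almeida–Thouless region.

**Method and credit.** We use stochastic localization as in [CE, EKZ]. Several ideas come from the zero-field proof [O1]:

- running a TAP recursion from a spin sample;
- matrix estimates that are uniform in diagonal coefficients;
- excluding unstable TAP solutions by a volume bound and a scalar entropy inequality;
- reweighting localization paths by $f^2$.

No result of [O1] is assumed. Conditioning on a TAP solution goes back to Bolthausen [Bol], and Gaussian comparison for its Hessian to Celentano [Cel]. Itô calculus for the TAP solution is also used in [DLSS].

The usual planted model is not available in a field. We replace it by a decoupling lemma valid for arbitrary fields (Lemma 7), which we apply twice, and an exact completion of squares for the Hessian (Lemma 8). Lemma 14 and a cutoff argument in Section 8 then give entropy factorization.

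## 2. Conventions

Functions act on vectors coordinatewise. We write $|u|$ for the Euclidean norm, and
$$\mathrm{av}(u)=\tfrac1n\textstyle\sum_iu_i,\qquad\langle u,w\rangle=\mathrm{av}(uw),\qquad \|u\|=|u|/\sqrt n,\qquad \overline{\mathrm{tr}}=\tfrac1n\mathrm{tr}.$$
The letter $g$ denotes a fresh standard Gaussian vector or scalar. Constants never depend on $n$ or $h$, and $n$ is large. "W.h.p." means with probability $1-o(1)$. For random scalars or vectors, $X\approx Y$ means $\mathbb E\|X-Y\|^2\to0$.

We say that $X$ is *nearly* $\nu_\omega$ *given* $\omega$ if $\mathbb E\,\mathrm{KL}(\mathrm{Law}(X\mid\omega)\,\|\,\nu_\omega)=o(n)$. This notion obeys the chain rule and data processing. We use the following standard facts.

- **Concentration.** A function of a GOE matrix that is $L$-Lipschitz in Frobenius norm deviates from its mean by $t$ with probability at most $2e^{-cnt^2/L^2}$. If it is Lipschitz only on a closed convex set, we first compose it with the projection onto that set.
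- **Coupling** [Tal]. If $W$ is nearly GOE given $\omega$, there is a GOE matrix $W'$, independent of $\omega$, with $\mathbb E\|W-W'\|_F^2\to0$. The same holds for compressions $PWP$ by an orthogonal projection $P=P(\omega)$.
- **Entropy inequality.** $Q(E)\log(1/P(E))\le\mathrm{KL}(Q\|P)+\log2$.
- **Sudakov–Fernique** [V]. For a GOE matrix $W$, a fixed orthogonal projection $P$ and a fixed function $\psi$ bounded above,
$$\sup_{\|u\|=1}\{\langle Pu,WPu\rangle+\psi(u)\}\le\sup_{\|u\|=1}\{2\beta\|Pu\|\langle g,Pu\rangle+\psi(u)\}+o(1)\quad\text{w.h.p.}\tag{SF}$$
The comparison holds for the expectations, and both suprema concentrate.

**Parameters.** Let $\theta_0^2=\beta^2(1-\tau^2/(1+\beta)^4)$. Then $\theta_0<1$ and $2\beta+\theta_0^2<3$. This is clear for $\beta<1$. For $\beta=1+e\ge1$,
$$2\beta+\theta_0^2-3=4e+e^2-\tau^2\beta^2/(1+\beta)^4\le(0.058-0.062)\tau^2<0 .$$
Fix $\theta\in(\theta_0,1)$ with $2\beta+\theta^2<3$, and set $\kappa=(1-\theta)^3/4$.

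**The TAP functional.** For $m\in(-1,1)^n$ put $v(m)=1-m^2$ and $b(m)=\beta^2\mathrm{av}\,v(m)$. For $a\in[0,1]$ define
$$\mathcal F_a(m)=\sum_i\sum_\pm\tfrac{1\pm m_i}2\log\tfrac{1\pm m_i}2-\tfrac a2m^\top Jm-\tfrac{na^2\beta^2}4(1-\|m\|^2)^2 .$$
Then
$$\nabla\mathcal F_a=\operatorname{artanh}m-aJm+a^2b\,m,\qquad \nabla^2\mathcal F_a=\mathrm{diag}(1/v)+a^2b-aJ-\tfrac{2a^2\beta^2}nmm^\top .$$
Call $m$ a *$\delta$-solution* for $(a,y)$ if $\|\nabla\mathcal F_a(m)-y\|\le\delta$. Call $(a,m)$ *stable* if $\nabla^2\mathcal F_a(m)\succeq\kappa$ and $b(m)\le\theta^2$. Let $\mathrm{rad}(a,m)$ be the distance from $(a,m)$ to the unstable pairs, in the metric $|a-a'|+\|m-m'\|$.

**Lemma 4.**

(a) Suppose $\mathrm{rad}(a,m)\ge r$ and $m$ is a $\delta$-solution for $(a,y)$ with $\delta<\kappa r/2$. Then the open $r$-ball about $m$ contains exactly one exact solution, and it lies within $\delta/\kappa$ of $m$.

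(b) If $\|J\|_{\rm op}\le2\beta+o(1)$, every $o(1)$-solution $m$ for $(1,h)$ has $b(m)\le\theta_0^2+o(1)$.

*Proof.* (a) The function $\mathcal F_a(m')-y\cdot m'$ is $\kappa$-strongly convex on the ball. It exceeds its value at $m$ when $\|m'-m\|>2\delta/\kappa$. Its minimizer avoids the boundary of the cube, where artanh blows up.

(b) We have $\tau\le\|\tanh h\|\le(1+\|J\|_{\rm op}+\beta^2)\|m\|+o(1)$. ∎

## 3. Properties of the disorder

Call a matrix $X$ *flat* if $\sum_i\max_j|X_{ji}|=o(n)$. For diagonal matrices $D_0=I,D_1,D_2,\dots$ define
$$U_0=I,\qquad U_1=J,\qquad U_{k+1}=JD_kU_k-\beta^2\,\overline{\mathrm{tr}}(D_k)\,D_{k-1}U_{k-1}.$$

**Proposition 5.** There are events $\mathcal G_n$ of probability $1-o(1)$ on which the following hold uniformly.

- **(G1)** $\|J\|_{\rm op}\le2\beta+o(1)\le3$. For a constant $\varepsilon_0>0$, every pair $(a,m)$ with $\mathrm{av}\,v(m)\le\varepsilon_0$ is stable.
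- **(G2)** For fixed $k\ge1$ and $L$, the matrix $U_k$ is flat, uniformly over $\|D_j\|_{\rm op}\le L$.
- **(G3)** If $(a,m)$ is stable and $G=(\nabla^2\mathcal F_a(m))^{-1}$, the two vectors with entries
$$\frac{(G^2)_{ii}}{v_i^2}-1-a^2\beta^2\,\overline{\mathrm{tr}}\,G^2,\qquad \frac{(GJG)_{ii}}{v_i^2}-2ab-a^2\beta^2\,\overline{\mathrm{tr}}\,GJG\tag{1}$$
have Euclidean norm at most $C$.
- **(G4)** Fix $\eta>0$. For all $v\in(0,1]^n$ with $b:=\beta^2\mathrm{av}(v)\le\theta^2$, the matrix $M=I+(b-J)\mathrm{diag}(v)$ satisfies
$$\tfrac12\overline{\mathrm{tr}}\log(M^\top M+\eta)\le b^2/(2\beta^2)+C\eta+o(1),$$
with $C$ independent of $\eta$.

*Proof.* By a diagonal argument, it suffices to treat fixed $k,L,\eta$.

**(G1).** The norm bound is standard. Let $S=\{i:v_i>\sqrt{\varepsilon_0}\}$, so that $|S|\le\sqrt{\varepsilon_0}\,n$, and let $X=aJ+2a^2\beta^2mm^\top/n$. Then $\|X\|_{\rm op}\le6$. For small $\varepsilon_0$, a union bound over principal submatrices gives $\|X_{SS}\|_{\rm op}\le1/4$. Hence $u^\top Xu\le\frac12|u_S|^2+150|u_{S^c}|^2$. Since $1/v_i\ge\varepsilon_0^{-1/2}$ off $S$, the Hessian is at least $1/2$.

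**(G2).** The sum defining flatness is $\max_S\mathrm{tr}(S^\top U_k)$, over the $(2n)^n$ matrices $S$ having a single nonzero entry $\pm1$ in each column. For fixed $D_j$, the matrix $\mathbb EU_k$ is diagonal, by invariance under conjugation by diagonal sign matrices.

Unroll the recursion. It expresses $U_k$ as a sum over sets of disjoint adjacent pairs of $J$'s in $JD_{k-1}J\cdots D_1J$, each chosen $JD_jJ$ being replaced by $-\beta^2\overline{\mathrm{tr}}D_j$. For a bounded diagonal $D$, only noncrossing pairings contribute at order $n$ to Wick's formula for $\mathbb E\,\mathrm{tr}(DU_k)$. Each such pairing contains an adjacent pair, so its contributions cancel by inclusion–exclusion. Thus $\mathbb E\,\mathrm{tr}(S^\top U_k)=O(1)$.

On $\{\|J\|_{\rm op}\le3\}$ the trace is $C\sqrt n$-Lipschitz, so a deviation $\varepsilon n$ has probability at most $e^{-c\varepsilon^2n^2}$. A union bound over $S$ and a $1/n$-net of the $D_j$ costs only $e^{O(n\log n)}$.

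**(G3), fixed parameters.** Fix $a$ and $v$ with $b=\beta^2\mathrm{av}(v)\le\theta^2$, and put $V=\mathrm{diag}(v)$. For now omit the rank-one term of the Hessian, and set
$$A=V^{-1}+a^2b-aJ,\qquad G=A^{-1},\qquad N=GV^{-1}=I-G(a^2b-aJ)=(I+V(a^2b-aJ))^{-1}.$$
For $\|u\|=1$,
$$\langle u,u/v\rangle+a^2b-2a\beta\langle g,u\rangle=\|(u-a\beta vg)/\sqrt v\|^2+o(1)\ge(1-\theta)^2-o(1).$$
By (SF), the event $\Omega=\{\|J\|_{\rm op}\le3,\ A\succeq\kappa\}$ holds w.h.p. On $\Omega$, both $G$ and $N$ are bounded.

Let $G^{(i)}$ be the inverse of $A$ with row and column $i$ deleted, padded with zeros. It is independent of the column $J_i$, and $G-G^{(i)}$ has rank one. Block inversion gives
$$Ne_i=N_{ii}(e_i+aG^{(i)}J_i),\qquad N_{ii}\big(1+v_i(a^2b-aJ_{ii}-a^2J_i^\top G^{(i)}J_i)\big)=1 .$$
Write $\epsilon_i$ for any error with $\mathbb E[\epsilon_i^2;\Omega]\le C/n$. For a bounded matrix $X$ independent of $J_i$ we have $J_i^\top XJ_i=\beta^2\overline{\mathrm{tr}}X+\epsilon_i$. Therefore
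$$\begin{aligned}(N^\top N)_{ii}&=N_{ii}^2(1+a^2\beta^2\overline{\mathrm{tr}}\,G^2)+\epsilon_i,\\ (N^\top JN)_{ii}&=N_{ii}^2(2a\beta^2\overline{\mathrm{tr}}\,G+a^2\beta^2\overline{\mathrm{tr}}\,GJG)+\epsilon_i,\\ N_{ii}-1&=a^2\beta^2G_{ii}(\overline{\mathrm{tr}}\,G-\mathrm{av}\,v)+\epsilon_i .\end{aligned}$$
Averaging the first line against $v_i^2$ gives $a^2\beta^2\mathrm{av}(G_{ii}^2)\le1+o(1)$. By Cauchy–Schwarz, $a^2\beta^2\mathrm{av}(v_iG_{ii})\le\theta+o(1)$. Averaging the third line against $v_i$ now gives $\overline{\mathrm{tr}}\,G-\mathrm{av}\,v=O(n^{-1/2})$ in probability.

Let $e(a,v,J)\in\mathbb R^{2n}$ collect the entries (1) for this $G$. We have shown that $|e|\le C$ with probability at least $3/4$, uniformly in $(a,v)$.

**(G3), all parameters.** Put $B=V^{1/2}AV^{1/2}$. If $\|J\|_{\rm op}\le3$ and $A\succeq\kappa$, then also $A\succeq V^{-1}-3$, and so $B\succeq\kappa/4$. Cover the parameter set by $e^{O(n)}$ convex cells, so small in sup norm that $B$ varies by at most $\kappa/12$ on each.

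Pick a point $p^\circ$ in a cell and let $\Omega^\circ=\{\|J\|_{\rm op}\le3,\ B(p^\circ)\succeq\kappa/6\}$. This closed convex set contains the event $\Omega$ of every $p=(a,v)$ in the cell. On it, $N$ is bounded throughout the cell. By the last formula for $N$, the map $J\mapsto e(p,J)$ is $C$-Lipschitz on $\Omega^\circ$, and $J\mapsto e(p,J)-e(p',J)$ is $C\|p-p'\|_\infty$-Lipschitz. Here we use that $|\mathrm{diag}X|$ and $\sqrt n\,|\overline{\mathrm{tr}}X|$ are at most $\|X\|_F$.

Let $\Pi$ be the projection onto $\Omega^\circ$, and consider the process $w\cdot e(p,\Pi J)$ with $|w|\le1$. Its means are bounded, by the previous step and concentration. Its centered increments are subgaussian at scale $Cn^{-1/2}(\|p-p'\|_\infty+|w-w'|)$. The covering numbers of the index set are at most $(C/\varepsilon)^{3n+1}$, so Dudley's bound gives $\mathbb E\sup\le C$. The supremum exceeds $C+t$ with probability at most $2e^{-cnt^2}$. Taking $t$ a large constant handles all cells at once.

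Finally, at a stable pair, restoring the rank-one term changes $G$ and $N$ by bounded rank-one matrices, by the resolvent identity. This changes (1) by $O(1)$ in Euclidean norm.

**(G4).** Fix $v$. Using a grid in $a$, w.h.p. $A\succeq\kappa/2$ for all $a\in[0,1]$. Since $(GJ)_{ii}=G_{ii}(J_{ii}+aJ_i^\top G^{(i)}J_i)$,
$$\partial_a\,\overline{\mathrm{tr}}\log A=\overline{\mathrm{tr}}\,G(2ab-J)=ab^2/\beta^2+o(1)$$
in probability. At $a=0$ we have $AV=I$, and at $a=1$ we have $AV=M$. So $\frac1n\log\det M=b^2/(2\beta^2)+o(1)$. As $M^{-1}=N^\top$ is bounded, regularizing by $\eta$ costs at most $C\eta$. The regularized trace is $C_\eta n^{-1/2}$-Lipschitz in $J$ and $C_\eta$-Lipschitz in $v$ for the sup norm. Concentration and a net make the bound uniform in $v$, as in (G2). ∎

## 4. The TAP recursion started from a spin configuration

Given $a,y$ and $x\in\{\pm1\}^n$, define $m^k=m^k(x;a,y)$ by
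$$m^0=x,\qquad m^{k+1}=\tanh\big(y+aJm^k-a^2b(m^k)m^{k-1}\big),$$
noting that $b(x)=0$. Let $\mathrm{err}_K(x;a,y,u)$ be the maximum, over $1\le k\le l\le K+2$, of
$$|\langle x-m^k,m^l\rangle|,\qquad|\langle x-m^k,u\rangle|,\qquad\|m^k-m^{k+1}\|^2-b(m^{k+1})\|m^{k-1}-m^k\|^2 .$$
On $\mathcal G_n$ and for $\|u\|\le3$, these quantities are $C_K$-Lipschitz in $(x,a,y)$ for the norm $\|\cdot\|$.

**Proposition 6.** For all $K$ and $\varepsilon>0$ there is $c>0$ such that, for all $J\in\mathcal G_n$, all $a,y$, all $\|u\|\le3$ and all $f$, the measure $\mu'=\mu_{aJ,y}$ satisfies

(i) $\mu'[f^2;\ \mathrm{err}_K>\varepsilon]\le\varepsilon\mu'[f^2]+\mathcal E_{\mu'}(f)/(cn)$;

(ii) $\mu'(\mathrm{err}_K>\varepsilon)\le e^{-cn}$.

*Proof.* For (i), take any sequence of data such that $\nu=f^2\mu'$ is a probability measure and $\mathcal E_{\mu'}(f)=o(n)$. We must show that $\mathrm{err}_K\approx0$ under $\nu$. In this proof write $J,\beta$ for $aJ,a\beta$. This only multiplies $U_k$ by $a^k$ and decreases $b$.

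*Observables.* Declare $x$ an observable of depth $0$, with $Z[x]=Jx$. Let $w^1,\dots,w^j$ be observables, and let $\varphi_i:\mathbb R^j\to\mathbb R$ have derivatives of orders $0$ to $3$ bounded uniformly in $i$ and $n$. Then
$$w_i=\varphi_i(Z[w^1]_i,\dots,Z[w^j]_i),\qquad Z[w]=Jw-\beta^2\sum_\alpha\mathrm{av}(\partial_\alpha\varphi)\,w^\alpha$$
define an observable $w$ of depth $1+\min_\alpha\mathrm{depth}(w^\alpha)$. The number of steps in a construction is fixed. Bounded deterministic vectors ($j=0$) have infinite depth, and $m^k=\tanh(y+Z[m^{k-1}])$ has depth $k$. All $w$ and $Z[w]$ are bounded and Lipschitz in $x$ for $\|\cdot\|$.

Let $x^{(i)}$ be $x$ with spin $i$ flipped. Let $\mathsf Dw$ be the matrix whose $i$th column is $(w(x)-w(x^{(i)}))/(2x_i)$. Write $\simeq$ for equality up to $o(\sqrt n)$ in Frobenius norm, uniformly in $x$. This relation preserves flatness.

We claim that $(\mathsf DZ[w],\mathsf Dw)\simeq$ a bounded sum of pairs $(U_k,D_{k-1}U_{k-1})$, with bounded diagonal matrices depending on $x$, and with $k\ge2$ unless $w=x$. Suppose this holds for the $w^\alpha$. Each $\mathsf DZ[w^\alpha]$ is flat and has columns of bounded Euclidean norm. So the fourth powers of its entries sum to $o(n)$, and Taylor's formula gives
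$$\mathsf Dw\simeq\sum_\alpha\Phi_\alpha\mathsf DZ[w^\alpha],\qquad\Phi_\alpha=\mathrm{diag}(\partial_\alpha\varphi).$$
The same formula for the vector $\partial_\alpha\varphi$ shows that the discrete gradient of the scalar $\mathrm{av}(\partial_\alpha\varphi)$ has Euclidean norm $o(1)$. Hence
$$\mathsf DZ[w]\simeq\sum_\alpha\big(J\Phi_\alpha\mathsf DZ[w^\alpha]-\beta^2\overline{\mathrm{tr}}(\Phi_\alpha)\,\mathsf Dw^\alpha\big).$$
This is the recursion for $U_k$, and the claim follows. In particular,
$$\textstyle\sum_i|w_i(x)-w_i(x^{(i)})|=o(n)\qquad\text{if depth}(w)\ge1.\tag{2}$$

We prove by induction on $k\ge1$ that
$$\langle m^{k-1}-m^k,w\rangle\approx0\quad\text{for every observable } w\text{ of depth at least }k.\tag{3}$$

*Base case.* The function $\Lambda=\langle x-m^1,w\rangle$ changes by $O(n^{-1/2})$ under a flip. In the sum $\Lambda^2=\frac1n\sum_i(x_i-m^1_i)\Lambda w_i$, replace $\Lambda w_i$ by its value at $x_i=1$. Also replace $m_i^1$ by $\mu'[x_i\mid x_{-i}]$, which differs from it by at most $|J_{ii}|$. By (2) and flatness of $J$, the total error is $o(1)$. Conditioning on $x_{-i}$ and using Cauchy–Schwarz,
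$$\nu[\Lambda^2]\le\tfrac Cn\textstyle\sum_i\mu'|\mathrm{Cov}_i(f^2,x_i)|+o(1)\le C\sqrt{\mathcal E_{\mu'}(f)/n}+o(1)\to0 .$$

*Inductive step.* Let $w$ have depth at least $k+1$. Put
$$r=Z[m^{k-1}]-Z[m^k],\qquad \Delta=\beta^2\|m^{k-1}-m^k\|^2,\qquad \tilde w=\psi(r,m^{k+1},w),$$
where $\psi\in C_c^\infty(\mathbb R^3)$. Then $\tilde w$ has depth $k$, and by symmetry of $J$,
$$\langle r,\tilde w\rangle=\langle m^{k-1}-m^k,J\tilde w\rangle-b(m^{k-1})\langle m^{k-2},\tilde w\rangle+b(m^k)\langle m^{k-1},\tilde w\rangle .$$
The vector $J\tilde w$ is the sum of $Z[\tilde w]$, of $\beta^2\mathrm{av}(\partial_1\psi)m^{k-1}$, and of bounded multiples of observables of depth at least $k$. By (3), only the second of these contributes. For $Z[\tilde w]$, apply (3) to a smooth truncation at height $L$, which costs $O(1/L)$.

By (3), both $\beta^2\langle m^{k-1}-m^k,m^{k-1}\rangle$ and $b(m^k)-b(m^{k-1})$ are $\approx\Delta$. We may also replace $m^{k-2}$ and $m^{k-1}$ by $m^k$ in the last two inner products. Thus
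$$\mathrm{av}\big[(r-\Delta m^k)\psi-\Delta\,\partial_1\psi\big]\approx0 .$$

Take a subsequential limit in law of $\Delta$ together with the empirical measure of $(r,m^{k+1},w)$. Write $(r,m',w)$ for a sample from the limiting measure. In these variables $m^k$ is $m=\partial_r\log(\cosh r+m'\sinh r)$. Almost surely the identity holds exactly for all $\psi$.

If $\Delta=0$, it forces $r=0$. Otherwise it says that, given $(m',w)$, the density of $r$ is proportional to $(\cosh r+m'\sinh r)e^{-r^2/2\Delta}$. In both cases $r=\Delta X+\sqrt\Delta\,g$, where $X=\pm1$ has conditional mean $m'$, and $m=\mathbb E[X\mid r,m',w]$. Therefore $\mathbb E[(m-m')w]=0$, which is (3) for $k+1$.

Pinsker's inequality and the Gaussian bound on mutual information also give
$$\mathbb E(m-m')^2\le2I(X;r\mid m',w)\le\Delta\,\mathbb E(1-m'^2).$$
This controls the third quantity in $\mathrm{err}_K$. Summing (3), and truncating $u$, controls the first two. So (i) holds.

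For (ii), suppose that $S=\{\mathrm{err}_K>\varepsilon\}$ has measure $e^{-o(n)}$ along a sequence. Take $f\propto e^{-\lambda\,\mathrm{dist}(x,S)}$, with Hamming distance and $\lambda\to0$ slowly. Then $\mathcal E_{\mu'}(f)=o(n)$, and $\nu$ concentrates within distance $\lambda n$ of $S$. There $\mathrm{err}_K>\varepsilon/2$, a contradiction. ∎

## 5. Decoupling and the Hessian

The first lemma says that, at a cost $o(n)$ in entropy, an approximate TAP solution has Gaussian cavity fields and constrains the matrix in only one direction.

**Lemma 7.** Let $y\in\mathbb R^n$ and $s\in[-1,1]^n$ be functions of a random $\omega$. Let $W$ be nearly GOE given $\omega$, with $\|W\|_{\rm op}\le C$. For $z\in\mathbb R^n$ set
$$d_z=\tanh(y+z)-s,\qquad b_z=b(\tanh(y+z)),\qquad R(z)=z-(W-b_z)d_z .$$
Suppose a random $z^\circ$ satisfies
$$R(z^\circ)\approx0,\qquad\|d_{z^\circ}\|^2\approx p,\qquad b_{z^\circ}\approx b,\qquad\langle z^\circ,d_{z^\circ}\rangle\approx\ell$$
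for constants $p>0$, $b<\theta^2$ and $\ell$. Then $\ell=bp$. Moreover there is $z\approx z^\circ$, built from $(\omega,W,z^\circ)$ and independent noise, such that:

- $z$ is nearly $N(0,\beta^2pI)$ given $\omega$;
- given $(\omega,z)$, $W$ is nearly a law $\mathsf K$ under which its compression to $d_z^\perp$ is that of a GOE matrix.

*Proof.* Put $\sigma=\beta\sqrt p$ and $D=(\ell-bp)/\sigma$. Let $\gamma_\sigma$ be the density of $N(0,\sigma^2I)$. Fix $\eta,\varepsilon>0$ and define
$$M=I+(b_{z^\circ}-W)\,\mathrm{diag}\,\mathrm{sech}^2(y+z^\circ),\qquad L=(M^\top M+\eta)^{-1/2},\qquad z=z^\circ+\varepsilon Lg .$$
Let $\mathsf K(dW)=\gamma_\varepsilon(R(z))\,\mathrm{GOE}(dW)/\pi(z)$, where $\pi(z)$ normalizes. The weight depends on $W$ only through $Wd_z$, so $\mathsf K$ has the stated property. Let $\mathsf H$ be the relative entropy of $(z,W)$ given $\omega$ with respect to $\gamma_\sigma(z)dz\,\mathsf K(dW)$. We must show that $D=0$ and $\mathsf H=o(n)$.

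*Upper bound.* With $\mathsf h$ denoting differential entropy,
$$\mathsf H=o(n)-\mathsf h(z\mid\omega,W)-\mathbb E\log\gamma_\varepsilon(R(z))+\mathbb E\log\frac{\pi(z)}{\gamma_\sigma(z)} .$$
Conditioning also on $z^\circ$, and using the coupling with (G4), gives
$$\tfrac1n\mathsf h(z\mid\omega,W)\ge\tfrac12\log(2\pi e\varepsilon^2)-b^2/(2\beta^2)-C\eta-o(1).$$
Taylor's formula gives $R(z)=R(z^\circ)+\varepsilon MLg$, up to an error whose norm $\|\cdot\|$ is at most $C\varepsilon^2/\eta+o(1)$ in $L^2$. The linear part of $b_z-b_{z^\circ}$ has variance $O(1/n)$ and is included in this error. As $\|ML\|_{\rm op}\le1$,
$$-\tfrac1n\mathbb E\log\gamma_\varepsilon(R(z))\le\tfrac12\log(2\pi e\varepsilon^2)+C_\eta\varepsilon+o(1).$$
Finally, $\pi(z)$ is the centered Gaussian density with covariance $(\beta^2\|d_z\|^2+\varepsilon^2)I+\beta^2d_zd_z^\top/n$, evaluated at $z+b_zd_z$. Note that $\|z\|^2$ is uniformly integrable, because $R(z^\circ)\approx0$. So as $n\to\infty$ and then $\varepsilon\to0$,
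$$\frac1n\mathbb E\log\frac{\pi(z)}{\gamma_\sigma(z)}\to-\frac1{2\sigma^2}\Big(2b\ell+b^2p-\frac{(\ell+bp)^2}{2p}\Big)=\frac{D^2}{4p}-\frac{b^2}{2\beta^2}.$$
Let $\varepsilon\ll\eta\to0$ slowly with $n$. Then $z\approx z^\circ$ and
$$\mathsf H/n\le D^2/(4p)+o(1).\tag{4}$$

*Lower bound.* Given $\omega$ and $i$, represent $z_i/\sigma$ in law as $Y(g)$, with $Y$ smooth and increasing. Let $\mathbf E$ average over $\omega$, $i$ and $g$. Superadditivity of relative entropy over coordinates and a change of variables give, as in [Tal],
$$\frac{\mathsf H}n\ge\mathbf E\Big[\frac{(Y-g)^2}2+Y'-1-\log Y'\Big]\ge\frac12\mathbf E\Big[(Y-g)^2+\frac{3(Y'-1)^2}{1+2Y'}\Big].$$
The second inequality holds because $t-1-\log t-\frac{3(t-1)^2}{2(1+2t)}$ vanishes at $1$ and has derivative $\frac{(t-1)^3}{t(1+2t)^2}$.

Write $m=\tanh(y_i+\sigma Y)$, $v=1-m^2$ and $d=m-s_i$. Gaussian integration by parts gives $\mathbf E[gd]=\sigma\mathbf E[vY']$. Hence
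$$D+o(1)=\mathbf E[Yd-\sigma v]=\mathbf E[(Y-g)d]+\sigma\mathbf E[v(Y'-1)].$$
The function $\Psi(m)=m-m^3/3$ is 1-Lipschitz on $[-1,1]$, so
$$\sigma\mathbf E[v^2Y']=\mathbf E[g(\Psi(m)-\Psi(s_i))]\le\sqrt p+o(1).$$
By Cauchy–Schwarz,
$$D^2\le\frac{2\mathsf H}n\Big(p+\frac{\sigma^2}3\mathbf E[v^2(1+2Y')]\Big)+o(1)\le\frac{2p\,\mathsf H}n\Big(1+\frac{b+2\beta}3\Big)+o(1).$$
Since $b+2\beta<3$, comparison with (4) forces $D=0$, and then $\mathsf H=o(n)$. ∎

Next fix constants $q,p\ge0$, put $\Delta=\beta^2p$, and let $t=t_n\ge0$. The *model law* of $(z,x,B,z')$ is as follows. First $z\sim N(0,\beta^2qI)$. Given $z$, the spins $x_i$ are independent with means $\tanh(h_i+z_i)$. Independently, $B\sim N(0,tI)$ and $z'\sim N(0,\Delta I)$. Put
$$m_0=\tanh(h+z),\quad m_1=\tanh(h+z+(t+\Delta)x+B+z'),\quad d=m_1-m_0,\quad\tilde x=x-m_0,$$
and $v_j=v(m_j)$, $b_j=b(m_j)$. Let $P$ project onto $\{m_0,d\}^\perp$. If $q=0$, omit $m_0$ from the definition of $P$ and omit all terms below with denominator $q$. Treat $d$ in the same way if $p=0$.

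**Lemma 8.** Suppose $(z,x,B,z')$ is nearly the model law. Let $J'$ be a symmetric matrix of bounded norm such that, given these vectors, $PJ'P$ is nearly the compression of a GOE matrix. Assume
$$\|m_0\|^2\approx q,\qquad\|d\|^2\approx p,\qquad J'm_0\approx z+b_0m_0,\qquad J'd\approx z'+b_1d,$$
and that $b_1\le\theta_0^2+o(1)$ w.h.p. If $\|J\|_{\rm op}\le3$ and $J\preceq J'+\beta^2\tilde x\tilde x^\top/n$, then for every sequence $\varepsilon_n\to0$, w.h.p. $\mathrm{rad}(1,m_1)>\varepsilon_n$.

*Proof.* It suffices to show that $\nabla^2\mathcal F_1(m')\succeq2\kappa-o(1)$, uniformly over $\|m'-m_1\|\le2\varepsilon_n$.

Let $\mathbf E$ denote model expectation at a uniformly chosen coordinate. Consider empirical averages of fixed functions of $(x,m_0,m_1,z,z',g)$ of at most quadratic growth. Under the model law they concentrate exponentially. By the entropy inequality, they equal their $\mathbf E$-values up to $o(1)$, w.h.p.

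In the model, $m_1$ is the conditional mean of $x$ given $z$ and $(t+\Delta)x+B+z'$. Hence $\langle d,m_0\rangle$, $\langle d,z\rangle$ and $\langle z',m_0\rangle$ are $o(1)$. Integration by parts gives $\langle z,m_0\rangle=b_0q+o(1)$ and $\langle z',d\rangle=b_1p+o(1)$. Comparing the actions on $m_0$ and $d$, and using the coupling, we obtain in operator norm
$$J'=\frac{zm_0^\top+m_0z^\top}{nq}+\frac{z'd^\top+dz'^\top}{np}+PWP+o(1),$$
with $W$ a GOE matrix independent of the vectors.

For $\|u\|=1$ put $\alpha_0=\langle u,m_0\rangle$, $\alpha_1=\langle u,m_1\rangle$, $\alpha_2=\langle u,x\rangle$, and
$$\xi=\alpha_0z/q+(\alpha_1-\alpha_0)z'/p+\beta\|Pu\|g .$$
Let $v'=v(m')$. By (SF), it suffices to bound from below, uniformly in $u$ and $m'$,
$$Q=\langle u,u/v'\rangle+b_1-2\langle u,\xi\rangle-\beta^2(\alpha_2-\alpha_0)^2-2\beta^2\alpha_1^2 .$$
Define
$$\phi=\alpha_0\tilde x-2\alpha_1m_1,\quad\psi=\alpha_2(x-m_1)-\phi,\quad\eta=\xi+\beta^2\psi,\quad\varrho^2=\alpha_0^2+\alpha_1^2+(\alpha_2-\alpha_1)^2 .$$
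Expanding shows $2\langle u,\psi\rangle-(\alpha_2-\alpha_0)^2-2\alpha_1^2=\varrho^2$. Thus
$$Q=\langle u,u/v'\rangle-2\langle u,\eta\rangle+b_1+\beta^2\varrho^2\ \ge\ \|u-v'\eta\|^2-\langle v',\eta^2\rangle+b_1+\beta^2\varrho^2.\tag{5}$$
The vector $\eta$ is a bounded combination of $z,z',g,x,m_0,m_1$, whose empirical squares are uniformly integrable. So $\langle v',\eta^2\rangle=\mathbf E[v_1\eta^2]+o(1)$ uniformly, with the coefficients treated as constants.

We compute this expectation. Up to $o(1)$, the Gaussian $\xi$ has variance $\beta^2$, covariance $\beta^2\alpha_0$ with $z$, and covariance $\beta^2\alpha_1$ with $z+z'$. Let $\partial$ be the derivation with $\partial m_0=\alpha_0v_0$, $\partial m_1=\alpha_1v_1$ and $\partial x=0$. For a polynomial $\Lambda$ in $(x,m_0,m_1)$, integration by parts reads
$$\mathbf E[\xi\Lambda]=\beta^2\mathbf E[(\partial+\alpha_0\tilde x)\Lambda]+o(1).$$
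The term $\alpha_0\tilde x$ comes from differentiating the law of $x$ given $z$. Note that $(\partial+\alpha_0\tilde x)(v_1\Lambda)=v_1(\partial+\phi)\Lambda$. Integrating by parts twice, and using $\mathbf E[v_1(x-m_1)^2]=\mathbf E[v_1^2]$, we get up to $o(1)$
$$\begin{aligned}\mathbf E[v_1\eta^2]&=b_1+\beta^4\mathbf E\big[v_1\big((\phi+\psi)^2+\partial\phi+2\partial\psi\big)\big]\\&=b_1+\beta^4\big(\alpha_0^2\,\mathbf E[v_0v_1]+(\alpha_1^2+(\alpha_2-\alpha_1)^2)\,\mathbf E[v_1^2]\big)\ \le\ b_1+\theta^2\beta^2\varrho^2 .\end{aligned}$$

Now (5) gives $Q\ge\|u-v'\eta\|^2+(1-\theta^2)\beta^2\varrho^2-o(1)$. Also $\|v'\eta\|\le\theta+\beta\varrho+o(1)$, so $1-\theta\le\|u-v'\eta\|+\beta\varrho+o(1)$. Hence $Q\ge(1-\theta)^3/2-o(1)=2\kappa-o(1)$. ∎

## 6. Stability of TAP solutions

**Proposition 9.** There is $\delta_0>0$ such that w.h.p. every $\delta_0$-solution for $(1,h)$ has $\mathrm{rad}(1,m)>\delta_0$. On this event there is a unique exact solution $\hat m$, and every $\delta$-solution with $\delta<\kappa\delta_0/2$ lies within $\delta/\kappa$ of it. Moreover $\langle\hat m,J\hat m\rangle-2b(\hat m)\|\hat m\|^2\to0$ in probability.

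*Proof.* Let $E_\delta$ be the event that $J\in\mathcal G_n$ and some $\delta$-solution $m$ has $\mathrm{rad}(1,m)\le\delta$. If no $\delta$ gives $\mathbb P(E_\delta)\le e^{-\delta n}$ for all large $n$ and all admissible $h$, then $\mathbb P(E_{\delta_n})\ge e^{-o(n)}$ along a sequence with $\delta_n\to0$.

Select $m$ measurably. Pass to a subevent of probability $e^{-o(n)}$, and to a subsequence, on which $\|m\|^2\to q$ and $\langle m,Jm\rangle$ converges. Conditioned on this event, $J$ is nearly GOE. By Lemma 4(b), $b(m)\le\theta_0^2+o(1)$.

If $q>0$, apply Lemma 7 with $W=J$, $y=h$, $s=0$ and $z^\circ=\operatorname{artanh}m-h$ to obtain $z$. If $q=0$, then $z^\circ\approx0$ and we take $z=0$. Sample $x$ from the model law given $z$. Lemma 8 applies with $t=p=0$ and $J'=J$. Since $m_1\approx m$, it contradicts $\mathrm{rad}(1,m)\le\delta_n$.

The map $z\mapsto\nabla\mathcal F_1(\tanh(h+z))-h$ is the identity plus a bounded map, so it has degree one. Its Jacobian determinant is positive at every zero. Hence it has exactly one zero, and Lemma 4(a) gives the distance bound.

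If the last assertion failed with probability bounded below, the same conditioning would contradict $\ell=bp$ in Lemma 7. (When $q=0$ the assertion is trivial.) ∎

Set $e_K(x;a,y)=\max_{u\in\{\hat m,J\hat m\}}\mathrm{err}_K(x;a,y,u)$.

**Lemma 10.** Let $J\in\mathcal G_n$ lie in the event of Proposition 9. There is $C$ with the following property. For each large $K$, with $\delta_K=C\theta^K$, there is $\varepsilon_K\in(0,\delta_K]$ such that $e_K(x;1,h)\le\varepsilon_K$ and $e_K(x;a,y)\le\varepsilon_K$ imply:

- $\|m^K(x;1,h)-\hat m\|\le\delta_K$, and $|\langle x-\hat m,u\rangle|\le\delta_K$ for $u\in\{\hat m,J\hat m\}$;
- $m^K(x;a,y)$ is a $\delta_K$-solution for $(a,y)$.

*Proof.* Suppose $b(m^k)\le\theta^2$ for $k\le K$. Then $\|m^k-m^{k+1}\|\le3\theta^k$ for $k<K$, if $\varepsilon_K$ is small. The recursion then shows that $m^K$ is an $O(\theta^K)$-solution.

For $(1,h)$, the norms $\|m^k\|^2$ are nonincreasing up to $O(\varepsilon_K)$, because $\langle m^k-m^{k+1},m^{k+1}\rangle=O(\varepsilon_K)$. Also
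$$\tau\le\|m^{k+2}\|+\|J\|_{\rm op}\|m^{k+1}\|+\beta^2\|m^k\|.$$
So $b(m^k)\le\theta^2$ for $k\le K$, and Proposition 9 gives the first claim.

For $(a,y)$ we then have $\|m^k\|^2\ge2\langle m^k,\hat m\rangle-\|\hat m\|^2\ge\|\hat m\|^2-4\delta_K$. By Lemma 4(b), again $b(m^k)\le\theta^2$ when $K$ is large. ∎

**Lemma 11.** W.h.p. $\log Z\ge\max_m\{h\cdot m-\mathcal F_1(m)\}-o(n)$.

*Proof.* Let $\Phi(a)=\max_m\{h\cdot m-\mathcal F_a(m)\}$, and let $Z_a$ be the partition function of $\mu_{aJ,h}$. Then $\Phi(0)=\log Z_0$.

Fix $a>0$ and apply the preceding results at inverse temperature $a\beta$. W.h.p. the maximizer is the unique solution $\hat m_a$. Put $q_a=\|\hat m_a\|^2$. By Proposition 9,
$$\Phi'(a)/n=\tfrac12\langle\hat m_a,J\hat m_a\rangle+\tfrac12a\beta^2(1-q_a)^2=\tfrac12a\beta^2(1-q_a^2)+o(1).$$
Gaussian integration by parts gives $\partial_a\mathbb E\log Z_a/n=\frac12a\beta^2(1-\mathbb E\langle x,x'\rangle^2)$, for independent samples $x,x'$ from $\mu_{aJ,h}$. Proposition 6(ii), used also with $u=x'$, and Lemma 10 give $\langle x,x'\rangle\approx\langle\hat m_a,x'\rangle\approx q_a$. Integrating in $a$ yields $\mathbb E\Phi(1)=\mathbb E\log Z+o(n)$. Both $\Phi(1)$ and $\log Z$ fluctuate by $O(\sqrt n)$. ∎

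Let $\mathcal G_n(h)$ be the intersection of $\mathcal G_n$ with the events of Proposition 9 and Lemma 11.

**Proposition 12.** There is $\delta_1>0$ such that the following holds for every $t\ge0$. Sample $J$, then $x\sim\mu_{J,h}$, and independently $B\sim N(0,tI)$. With probability at most $e^{-\delta_1n}$, we have $J\in\mathcal G_n(h)$ and there is a $\delta_1$-solution $m$ for $(1,h+tx+B)$ with $\mathrm{rad}(1,m)\le\delta_1$ and
$$|\langle x-m,m\rangle|,\quad|\langle x-m,u\rangle|,\quad|\langle x-\hat m,u\rangle|\ \le\ \delta_1\qquad(u\in\{\hat m,J\hat m\}).\tag{6}$$

*Proof.* Suppose not. As before, condition along a sequence on an event of probability $e^{-o(n)}$ on which all this holds with $\delta_1$ replaced by $o(1)$. We may assume that $\|\hat m\|^2\to q$ and $\|m-\hat m\|^2\to p$, and that $\langle\hat m,J\hat m\rangle$ and $\langle m-\hat m,J(m-\hat m)\rangle$ converge. Under the conditioned law, $J$ is nearly GOE, and $(x,B)$ is nearly $\mu_{J,h}\otimes N(0,tI)$ given $J$.

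*Step 1: decouple $\hat m$.* Apply Lemma 7 to $\hat m$ as in Proposition 9. This gives $z$, a law $\mathsf K$, and $m_0=\tanh(h+z)\approx\hat m$, with $Jm_0\approx z+b_0m_0$. Given $J$, the vector $z$ is independent of $(x,B)$. Let $P_0$ project onto $m_0^\perp$. If $q=0$, take instead $z=0$, $\mathsf K=\mathrm{GOE}$ and $P_0=I$.

*Step 2: plant $x$.* Let $\mathsf p$ be the product measure with mean $m_0$. Put $\tilde x=x-m_0$ and $\bar x=P_0\tilde x$. By (6), $\langle\tilde x,m_0\rangle\approx0$. Hence $\bar x\approx\tilde x$ and $\|\bar x\|^2\approx1-q$. Inserting $m_0$ in Lemma 11 gives
$$\begin{aligned}\log\frac{\mu_{J,h}(x)}{\mathsf p(x)}&\le\tfrac12\tilde x^\top J\tilde x+\tilde x\cdot(Jm_0-z)-\tfrac{n\beta^2}4(1-\|m_0\|^2)^2+o(n)\\&=\Lambda+o(n),\qquad\text{where }\Lambda=\tfrac12\bar x^\top J\bar x-\tfrac{n\beta^2}4\|\bar x\|^4 .\end{aligned}$$
The errors are $o(n)$ in $L^1$. So in the reference law of $(z,J,x,B)$ we may replace $\mathsf K(dJ)\,\mu_{J,h}(x)$ by $\mathsf p(x)\,e^{\Lambda}\mathsf K(dJ)$, and the relative entropy remains $o(n)$.

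The measure $e^\Lambda\mathsf K$ is a probability measure, under which $P_0JP_0$ is a compressed GOE matrix shifted by $\beta^2\bar x\bar x^\top/n$. Put $J'=J-\beta^2\tilde x\tilde x^\top/n$. We conclude that $\omega=(z,x,B)$ is nearly its model law, and that $P_0J'P_0$ is nearly a compressed GOE matrix given $\omega$.

*Step 3: decouple $m$.* Let $W^\flat$ be an independent GOE matrix conditioned to have norm at most 3, and set
$$W=P_0J'P_0+W^\flat-P_0W^\flat P_0 .$$
This matrix is bounded and nearly GOE given $\omega$. Put $d^\circ=m-m_0$ and $\Delta=\beta^2p$. By (6),
$$\langle d^\circ,m_0\rangle\approx0,\quad\langle d^\circ,Jm_0\rangle\approx0,\quad\langle\tilde x,d^\circ\rangle\approx p,\quad b_0-b(m)\approx\Delta,\quad J'm_0\approx Jm_0 .$$
Together with the independence of $W^\flat$, these give $Wd^\circ\approx J'd^\circ\approx Jd^\circ-\Delta\tilde x$.

Let $y=h+z+(t+\Delta)x+B$ and $z^\circ=\operatorname{artanh}m-y$. The equation for $m$ gives
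$$z^\circ\approx Jm-b(m)m-z-\Delta x\approx Jd^\circ+b_0m_0-b(m)m-\Delta x\approx(W-b(m))d^\circ .$$
Also $b(m)\le b(\hat m)+o(1)\le\theta_0^2+o(1)$. If $p>0$, Lemma 7 with $s=m_0$ supplies $z'\approx z^\circ$. If $p=0$, take $z'=0\approx z^\circ$.

Since $PWP=PJ'P$, all hypotheses of Lemma 8 hold, and $m_1\approx m$. This contradicts $\mathrm{rad}(1,m)\to0$. ∎

## 7. Localization

Fix $J\in\mathcal G_n(h)$. For a constant $T$ chosen below, put
$$(\Gamma_t,a_t)=(I,1)\ \text{ on }[0,T],\qquad(\Gamma_t,a_t)=(J+4I,\ T+1-t)\ \text{ on }(T,T+1].$$
Under $\mathbb P_\nu$, sample $x\sim\nu$ and an independent Brownian motion $B$, and observe
$$y_0=h,\qquad dy_t=\Gamma_tx\,dt+\Gamma_t^{1/2}dB_t .$$
Let $\mathcal Y_t$ be the filtration of $y$. We use the standard identities of stochastic localization [CE].

Under $\mathbb P_\mu$, the posterior of $x$ is $\mu_t=\mu_{a_tJ,y_t}$. In particular $\mu_{T+1}$ is a product measure. Moreover $dy_t=\Gamma_t\mu_t[x]dt+\Gamma_t^{1/2}d\tilde B_t$ for a $\mathcal Y$-Brownian motion $\tilde B$.

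If $\nu=F\mu$, the density of $\mathbb P_\nu$ on $\mathcal Y_t$ is $\mu_t[F]$, and the posterior is $\nu_t=F\mu_t/\mu_t[F]$. Girsanov's theorem gives, for a stopping time $\varsigma\le T+1$,
$$\mathrm{KL}(\mathbb P_\nu\|\mathbb P_\mu)\big|_{\mathcal Y_\varsigma}=\tfrac12\mathbb E_\nu\int_0^\varsigma\big|\Gamma_t^{1/2}(\nu_t[x]-\mu_t[x])\big|^2dt.\tag{7}$$
At a fixed time $t$, the left side equals $\mathrm{Ent}_\mu F-\mathbb E_\mu\mathrm{Ent}_{\mu_t}F$. Since conditioning decreases variance and entropy on average,
$$\mathbb E_\mu\mathcal E_{\mu_t}(f)\le\mathcal E_\mu(f),\qquad\mathbb E_\mu\mathcal H_{\mu_t}(F)\le\mathcal H_\mu(F).\tag{8}$$

**Choice of $T$.** Given any $x$, with probability $1-e^{-cn}$, at most $T^{-1/4}n$ coordinates of $y_T$ lie in $[-T^{1/4},T^{1/4}]$, and $\sup_{t\ge T}\|y_t-y_T\|$ is at most an absolute constant. Then every 1-solution $m$ for $(a_t,y_t)$ with $t\ge T$ has $\mathrm{av}\,v(m)\le CT^{-1/4}$. Fix $T$ so that this is at most $\varepsilon_0/2$. By (G1), such solutions have $\mathrm{rad}\ge\varepsilon_0/4$.

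**The TAP branch.** Put $r=\min(\delta_0,\delta_1,\varepsilon_0)/8$. By the implicit function theorem, $\hat m$ extends to a continuous adapted solution of $\nabla\mathcal F_{a_t}(\hat m_t)=y_t$, up to the first time $\zeta$ at which $\mathrm{rad}(a_t,\hat m_t)=r$. The equation keeps the solution away from the boundary of the cube. Set $\zeta=\infty$ if there is no such time in $[0,T+1]$.

Write $m_t^K=m^K(x;a_t,y_t)$. Call the path *$K$-regular* if $e_K(x;a_t,y_t)\le\varepsilon_K$ for all $t$. If $\delta_K\le\kappa r/4$, then on a $K$-regular path
$$\|m_t^K-\hat m_t\|\le\delta_K/\kappa\qquad\text{for all }t\le\zeta.\tag{9}$$
Indeed, this holds at $t=0$ by Lemma 10, and the distance is continuous in $t$. Whenever the distance is below $r$, strong convexity and Lemma 10 bound it by $\delta_K/\kappa\le r/4$.

For any fixed tolerance there is a finite time grid such that, given any $x$, with probability $1-e^{-cn}$, the pair $(a_t,y_t)$ moves by less than that tolerance within each grid interval. So $K$-regularity can be checked on a fixed grid, with $\varepsilon_K/2$ in place of $\varepsilon_K$.

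**Lemma 13.** There is $c_0>0$ such that, w.h.p. over $J$, $\mathbb P_\mu(\zeta<\infty)\le e^{-2c_0n}$.

*Proof.* Fix $K$ large, with $\delta_K\le\kappa r/4$, and fix a fine grid. By Proposition 6(ii) applied to $\mu_t$, the path is $K$-regular except with exponentially small probability. By Lemma 10, $m=m_t^K$ is then a $\delta_1$-solution satisfying (6).

Apply Proposition 12 and Markov's inequality in $J$. For typical $J$, outside a further exponentially small event, $\mathrm{rad}(1,m_t^K)>\delta_1$ at all grid times $t\le T$. By the fineness of the grid and the choice of $T$, we get $\mathrm{rad}(a_t,m^K_t)\ge2r$ for all $t$. If $\zeta$ were finite, (9) would give $\mathrm{rad}(a_\zeta,\hat m_\zeta)>r$, which is false. ∎

Fix such a $J$ from now on, and let
$$\zeta'=\inf\{t:\mathbb P_\mu(\zeta<\infty\mid\mathcal Y_t)\ge e^{-c_0n}\}\le\zeta .$$
By Doob's inequality, $\mathbb P_\mu(\zeta'<\infty)\le e^{-c_0n}$.

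**Lemma 14.** There are constants $\rho,C_1>0$ such that, whenever $t<\zeta'$:

(i) $|\mu_t[x]-\hat m_t|\le C_1$;

(ii) every $y$ with $\|y-y_t\|\le\rho$ is *$t$-tame*, meaning that $\mu'=\mu_{a_tJ,y}$ satisfies
$$\log\mu'\big[e^{u\cdot(x-\mu'[x])}\big]\le C_1|u|^2\qquad\text{for all }u .$$

*Proof.* Take $\rho=\min(c_0,\kappa r)/8$ and $\|u\|\le2\rho$. Restart the observation at time $t$ with $x\sim\mu_{a_tJ,y_t+u}$. This law has density at most $e^{4\rho n}$ with respect to $\mu_t$. So $\zeta<\infty$ still has probability at most $e^{-c_0n/2}$.

The posterior at time $s\ge t$ is now $\mu_{a_sJ,y_s+u}$, and its mean $\bar m_s$ is a martingale. For $s\le\zeta$, Lemma 4(a) gives a solution $m=m_s^u$ for $(a_s,y_s+u)$ within $r/4$ of $\hat m_s$. It is stable, continuous and adapted.

Write $\Gamma=\gamma I-\dot aJ$ with $\gamma\in\{1,4\}$. Put $G=(\nabla^2\mathcal F_a(m))^{-1}$ and $S=G\Gamma G$. Itô's formula applied to $\nabla\mathcal F_{a_s}(m)=y_s+u$ gives
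$$dm=G\big[\Gamma(\bar m_s-m)+\mathcal R\big]ds+G\Gamma^{1/2}d\tilde B,\qquad\mathcal R=\Gamma m-\dot a\,\partial_a\nabla\mathcal F_a-\tfrac12\nabla^3\mathcal F_a[S].$$
Direct differentiation yields
$$\mathcal R_i=m_i\Big(\gamma-2\dot aa\,b(m)+a^2\beta^2\overline{\mathrm{tr}}\,S-\frac{S_{ii}}{v_i^2}\Big)+\frac{2a^2\beta^2}n(Sm)_i .$$
Since $S=\gamma G^2-\dot aGJG$, property (G3) gives $|\mathcal R|\le C$.

Let $\varphi(s)=\mathbb E|\bar m_{s\wedge\zeta}-m^u_{s\wedge\zeta}|$. At time $T+1$ we have $a=0$, and the TAP solution equals the true mean. Hence $\varphi(T+1)\le2\sqrt n\,e^{-c_0n/2}$. Taking conditional expectations in the Itô formula,
$$\varphi(s)\le\varphi(T+1)+C\int_s^{T+1}(\varphi(s')+1)\,ds' .$$
Gronwall's inequality gives $|\mu_{a_tJ,y_t+u}[x]-m_t^u|\le C$. The case $u=0$ is (i).

The map $u\mapsto m_t^u$ is $1/\kappa$-Lipschitz. So the log-Laplace transform in (ii) has gradient of norm at most $C(1+|u|)$ for $|u|\le\rho\sqrt n$. This proves (ii) for $1\le|u|\le\rho\sqrt n$. The case $|u|\le1$ follows from the bounded exponential moments at $|u|=1$ and the vanishing mean. For $|u|\ge\rho\sqrt n$, use the trivial bound $2\sqrt n|u|$. ∎

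**Lemma 15.** There is $c_1>0$ such that, if $\nu=f^2\mu$ is a probability measure and $\mathcal E_\mu(f)\le c_1n$, then $\mathbb P_\nu(\zeta'<\infty)<1/2$.

*Proof.* Consider any sequence with $\mathcal E_\mu(f)=o(n)$. By Proposition 6(i) and (8), $\mathrm{err}_K(x;a_t,y_t,u_t)\approx0$ under $\mathbb P_\nu$, for fixed $K,t$ and any $\mathcal Y_t$-measurable $u_t$ with $\|u_t\|\le3$. In particular, the path is $K$-regular w.h.p. under $\mathbb P_\nu$.

Take $u_t=(\nu_t[x]-\hat m_t)\mathbf 1_{t<\zeta}$. By (9),
$$\mathbb E_\nu\|u_t\|^2=\mathbb E_\nu\langle x-m_t^K,u_t\rangle+\mathbb E_\nu\langle m^K_t-\hat m_t,u_t\rangle\le2\delta_K/\kappa+o(1).$$
As $K$ is arbitrary, $\mathbb E_\nu\|u_t\|^2\to0$. Together with Lemma 14(i), this shows that (7) is $o(n)$ for $\varsigma=\zeta'\wedge(T+1)$. The entropy inequality gives $\mathbb P_\nu(\zeta'<\infty)\to0$. ∎

## 8. Proofs of the main results

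**Proof of Theorem 1.** Let $\pi_t(x)$ be the probability, given $x$, that $y_t$ is not $t$-tame. We first show that, for all $t$ and all functions $w$,
$$n\,\mu[w^2\pi_t]\le C\,\mathcal E_\mu(w)+Cn^{-1/2}\mu[w^2].\tag{10}$$

Let $S=\{\pi_t\ge n^{-2}\}$, and let $S^+$ be its Hamming neighbourhood of radius $n^{3/4}$. Given $x$, the field $y_t$ is Gaussian with mean $h+\Sigma_tx$ and covariance $\Sigma_t=\int_0^t\Gamma_s\,ds\preceq(T+7)I$. For $x\in S$, Gaussian concentration puts $y_t$ within Euclidean distance $C\sqrt{\log n}$ of a non-tame field with probability at least $1/2$. For $x\in S^+$ the same holds with distance $Cn^{3/8}<\rho\sqrt n$. By Lemma 14(ii), this forces $\zeta'\le t$.

By Lemma 15, every $f$ supported on $S^+$ therefore satisfies $\mathcal E_\mu(f)\ge c_1n\,\mu[f^2]$. Apply this to $f=w\chi$, where $\chi=(1-n^{-3/4}\mathrm{dist}(x,S))_+$. A flip changes $\chi$ by at most $n^{-3/4}$, so
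$$c_1n\,\mu[w^2;S]\le\mathcal E_\mu(w\chi)\le2\mathcal E_\mu(w)+2n^{-1/2}\mu[w^2].$$
Since $\pi_t\le\mathbf 1_S+n^{-2}$, (10) follows.

Now let $F=f^2$ with $f>0$ and $\mu[F]=1$, and put $\varphi(t)=\mathbb E_\mu\mathrm{Ent}_{\mu_t}F$. By (7),
$$-\varphi'(t)\le C\,\mathbb E_\mu\Big[\mu_t[F]\,\big|\nu_t[x]-\mu_t[x]\big|^2\Big].$$
If $y_t$ is $t$-tame, the variational formula for entropy bounds the integrand by $4C_1\mathrm{Ent}_{\mu_t}F$. For any $y_t$, Cauchy–Schwarz bounds it by
$$n\,\mu_t[F]\,\Big(\mu_t\Big|\frac F{\mu_t[F]}-1\Big|\Big)^2\le8n\,\mathrm{Var}_{\mu_t}f\le8n\,\mu_t[(f-1)^2].$$
Hence $-\varphi'\le C\varphi+Cn\,\mu[(f-1)^2\pi_t]$.

Squared Hellinger distance is at most relative entropy. This gives $\mathcal E_\mu(f)\le\mathcal H_\mu(F)$ and $\mu[(f-1)^2]\le\mathrm{Ent}_\mu F$. So (10) with $w=f-1$ yields
$$-\varphi'\le C\varphi+C\mathcal H_\mu(F)+Cn^{-1/2}\mathrm{Ent}_\mu F .$$
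Entropy tensorizes for the product measure $\mu_{T+1}$, so $\varphi(T+1)\le\mathcal H_\mu(F)$ by (8). Gronwall's inequality gives
$$\mathrm{Ent}_\mu F=\varphi(0)\le C\mathcal H_\mu(F)+Cn^{-1/2}\mathrm{Ent}_\mu F .$$
For large $n$ the last term is absorbed. The case $F\ge0$ follows by continuity. ∎

**Proof of Theorem 2.** Take $\tau=0$ and $\theta=0.9$, so that $\kappa=1/4000$ and $b(m)\le\theta^2$ always. We show that w.h.p. every pair $(a,m)$ is stable.

Fix $a$ and put $\beta'=a\beta\le0.58$. Use (SF) and $\langle m,u\rangle^2\le\mathrm{av}((1-v)u^2)$. Up to $o(1)$, the smallest eigenvalue of $\nabla^2\mathcal F_a(m)$ over all $m$ is at least
$$0.4+\inf_{u,v}\mathrm{av}\Big[\Big(\frac1v-0.4-2\beta'^2(1-v)\Big)u^2-2\beta'gu+\beta'^2v\Big].$$
We have $1-0.4v-0.6728\,v(1-v)\ge0.57$, so the coefficient of $u^2$ is at least $0.57/v$. Each term of the average is therefore at least $-\beta'^2(g^2/0.57-1)_+$. For $s=0.57$,
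$$\mathbb E(g^2-s)_+=1-s+\mathbb E(s-g^2)_+\le1-s+\frac{4s^{3/2}}{3\sqrt{2\pi}}<0.66 .$$
Since $0.4-0.3364\cdot0.66/0.57>0.01$, the Hessian is at least $0.01$ w.h.p. A finite grid in $a$ gives stability of all pairs.

Thus for every $h$ the TAP solution is unique and $\zeta=\infty$ on every path. The proof of Lemma 14 then uses only (G1) and (G3), which do not involve $h$. It shows that every field is $t$-tame for every $t$. The preceding proof applies with $\pi_t\equiv0$. ∎

**Proof of Corollary 3.** Linearizing AT$(C)$ at $F=1$ gives $\mathrm{Var}_\mu f\le C\mathcal E_\mu(f)$. In the notation of [BLO], this is $\langle\mathcal Lf,\mathcal Lf\rangle_\mu\ge C^{-1}\langle\mathcal Lf,f\rangle_\mu$. The bound $\mathrm{Ent}_iF\le\mathrm{Cov}_i(F,\log F)$ gives the modified log-Sobolev inequality. By convexity, each Glauber step contracts relative entropy by a factor $1-1/(Cn)$.

For the mixing time we use a burn-in, as in [W]. After $\lceil n\log(2n/\varepsilon)\rceil$ steps, every site has been updated except with probability $\varepsilon/2$. Let $p_i(s)\propto e^{h_is}$. An update at site $i$ produces the spin $s$ with probability at most $p_i(s)e^{2\sum_j|J_{ij}|}$, and $\mu(x)\ge e^{-3n}\prod_ip_i(x_i)$. So, given an update sequence that covers all sites, the law of the chain has density at most $e^{O(n^{3/2})}$ with respect to $\mu$. Entropy contraction and Pinsker's inequality finish the proof in $O(n\log(n/\varepsilon))$ further steps. ∎
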